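# Arthur's multiplicity formula for groups of inner type A

Claude

*Autonomous unpublished manuscript*

**Résumé.** On démontre la formule de multiplicité d'Arthur pour tout le spectre discret des groupes réductifs de type A intérieur sur un corps de nombres, paramètres non génériques compris.

**Abstract.** Let $F$ be a number field, and consider a connected reductive $F$-group whose simple factors are all of inner type A, for example $\mathrm{SL}_m(D)$ for a division algebra $D$. We prove Arthur's multiplicity formula for its whole discrete spectrum, non-generic parameters included. The main step is a product formula. If a discrete representation of $\mathrm{GL}_m(D)$ is stable under a Hecke character $\omega$, then multiplication by $\omega$ is the tensor product of the local operators normalized by endoscopic character identities. The proof compares two trace formulas whose geometric sides contain only regular elliptic terms. It imposes no local condition on the representation and does not use the weighted fundamental lemma.

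**Contents.** 1. Introduction. 2. The local theory. 3. Discrete representations. 4. Statement of the results. 5. Comparison of the trace formulas. 6. On the operator $I_\omega$. 7. Proof of the results of 4.3 and 4.4.

## 1. Introduction

**1.1. The multiplicity formula: state of the art.** Arthur [A1, A2] conjectured that the discrete spectrum of a reductive group is a sum indexed by parameters $\psi$, and that a member $\rho$ of the packet of $\psi$ occurs in the corresponding summand with multiplicity
$$|\mathcal S_\psi|^{-1}\sum_{s\in\mathcal S_\psi}\varepsilon_\psi(s)\langle s,\rho\rangle .$$
The pairing is defined by local endoscopic character identities, whose normalizations are tied together by the canonical adelic transfer factor. For generic parameters the conjecture is due to Kottwitz [K].

The first case, that of $\mathrm{SL}_2$ and its inner forms, is due to Labesse and Langlands [LL]. Hiraga and Saito [HS] constructed the tempered local packets of the inner forms of $\mathrm{SL}_n$ and obtained multiplicity formulas for generic parameters; see the survey [Li]. Labesse and Schwermer [LSc] studied the restriction of cusp forms along central morphisms. To our knowledge, the formula has not been proved for the non-generic parameters of the inner forms of $\mathrm{SL}_n$, nor for general groups of this type.

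**1.2. Reminders on automorphic induction.** Let $\pi$ be a discrete representation of $\mathrm{GL}_m(D)$ with $\omega\pi\simeq\pi$. Multiplication by $\omega$ defines an operator $I_\omega$ on the space of $\pi$. These operators govern the restriction of $\pi$ to $\mathrm{SL}_m(D)$, and the problem is to compute them from local data.

For $D=F$, the character identities of automorphic induction are due to Henniart and Herb [HH] for generic $p$-adic representations, and Hiraga and Ichino [HI] determined their constants. Fatou and Lemaire [FL] extended the identities to all unitary representations and factorized $I_\omega$ on the residual spectrum. They use the stabilized twisted trace formula [MW2] and Whittaker functionals.

For $D\neq F$ there are no Whittaker functionals. Moreover, a non-generic $\pi$ may be cuspidal, so it cannot be reached through residues of Eisenstein series. For example, let $\mu$ be a dihedral cuspidal representation of $\mathrm{GL}_2$, and let $D$ have degree 4 and ramify only where $\mu$ is supercuspidal. The residual representation of $\mathrm{GL}_4$ built from $\mu$ transfers to a cuspidal representation of $D^\times$ with a self-twist.

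**1.3. Description of the results.** We factorize $I_\omega$ for every discrete representation of every inner form of $\mathrm{GL}_n$ (Theorem 4.1.1). We deduce the multiplicity formula for every group of inner type A (Theorem 4.4.1). Besides $\mathrm{SL}_m(D)$, this covers its central quotients and the spin, similitude spin and special orthogonal groups of quadratic forms of dimension 6 and trivial signed discriminant.

We treat number fields only, and the local identities are proved for the localizations of global parameters. We do not normalize the local pairings by rigid inner twists, since the formula involves only their product.

**1.4. On the proof.** We compare the trace formula of $\mathrm{GL}_m(D)$ twisted by $\omega$ with that of a general linear group over the cyclic extension defined by $\omega$, and we separate representations by poles of Rankin–Selberg $L$-functions. In the split case this is the method of [FL].

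One could now use the full stabilization, since Halleck-Dubé [HD] has proved the weighted fundamental lemma for non-split groups. We give a direct argument instead. We choose a Hecke character $\chi$ of large prime order, ramified at a single place $w$. A suitable test function at $w$ forces every characteristic polynomial in the trace formula to be irreducible, by the product formula for $\chi$. Yet it has non-zero trace on every spherical representation. The function is a substitute for the supercuspidal coefficient in the simple trace formula of Deligne and Kazhdan (cf. [FK]), and $w$ is chosen in the same way as a Taylor–Wiles prime.

The price is that Hecke operators can only be varied at the places where $\chi$ is trivial. An argument of Rajan and Ramakrishnan [R, §2] shows that these places suffice. The continuous spectrum is removed by Langlands' argument on atoms of measures [La].

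**1.5. Organization of the article.** Sections 2 and 3 contain the local and global preliminaries. The results are stated in section 4. Section 5 compares the trace formulas, section 6 factorizes $I_\omega$, and section 7 deduces the multiplicity formula.

**1.6. Notation.** Let $\mathbb A$ be the adele ring of $F$. At a finite place $v$, let $\mathfrak o_v$ be the ring of integers and $q_v$ the residue cardinality. For a connected reductive group $G$, let $\mathfrak A_G$ be the identity component of the real points of the maximal split central torus of $\mathrm{Res}_{F/\mathbb Q}G$. Put
$$X_G=G(F)\mathfrak A_G\backslash G(\mathbb A).$$
A *discrete representation* is an irreducible subrepresentation of $L^2(X_G)$.

Hecke characters are unitary, and are viewed as characters of the unit group of a central simple algebra through the reduced norm. We write $c_v(\pi)$ for the multiset of Satake eigenvalues of $\pi_v$, and $D_G$ for the Weyl discriminant. Formulas are numbered within each subsection.

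## 2. The local theory

In this section $A$ is a central simple $F$-algebra of degree $n$, and $G=A^\times$. Let $\omega$ be a Hecke character of finite order $d$ dividing $n$. Let $E/F$ be the associated cyclic extension, with Galois group $\Gamma=\langle\sigma\rangle$. Put $r=n/d$ and $H=\mathrm{Res}_{E/F}\mathrm{GL}_r$. We suppose given an embedding $E\subset A$, with centralizer $B$.

**2.1. Transfer factors.** For $\delta\in H(F_v)$, let $P_\delta\in E_v[X]$ be its characteristic polynomial and put $Q_\delta=\prod_{i=0}^{d-1}\sigma^iP_\delta\in F_v[X]$. Call $\delta$ *$G$-regular* if $Q_\delta$ is separable. Such a $\delta$ is *related* to $\gamma\in G(F_v)$ if $Q_\delta$ is the reduced characteristic polynomial of $\gamma$.

Put
$$R(\delta)=\prod_{0\le i<j<d}\mathrm{Res}(\sigma^iP_\delta,\sigma^jP_\delta),\qquad \eta=(-1)^{r(d-1)} .$$
Then $R(\sigma\delta)=\sigma R(\delta)=\eta R(\delta)$. Fix $e\in E^\times$ with $\sigma e=\eta e$. The transfer factor of [HH] is $\Delta_v^*(\delta)=\omega_v(eR(\delta))$.

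Suppose that $\delta$ is related to $\gamma$. Sending $X$ to $\gamma$ embeds $E_v[X]/(P_\delta)\simeq F_v[X]/(Q_\delta)$ in $A_v$. The resulting embedding of $E_v$ is conjugate to the given one by the Skolem–Noether theorem, because each idempotent has the same reduced rank in both. Hence $\gamma=x^{-1}\gamma_0x$, where $\gamma_0\in B_v^\times$ has reduced characteristic polynomial $P_\delta$ over $E_v$. The coset $B_v^\times x$ is unique, and $\omega_v$ is trivial on $B_v^\times$. We may therefore define
$$\Delta_v(\delta,\gamma)=\Delta_v^*(\delta)\,\omega_v(x).$$
For unrelated pairs we put $\Delta_v=0$.

If $\delta$ and $\gamma$ are rational and related, then $x$ may be taken rational. Thus
$$\prod_v\Delta_v(\delta,\gamma)=1.\tag{1}$$
Choose $n_\sigma\in A^\times$ normalizing $E$ and inducing $\sigma$. Replacing $\gamma_0$ by $n_\sigma\gamma_0n_\sigma^{-1}$ gives
$$\Delta_v(\sigma\delta,\gamma)=\epsilon_v\Delta_v(\delta,\gamma),\qquad \epsilon_v=\omega_v(\eta\,\mathrm{Nrd}\,n_\sigma),\qquad\prod_v\epsilon_v=1.\tag{2}$$
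Finally, at an archimedean place, $\Delta_v$ is unchanged when both variables are multiplied by the same positive real number.

**2.2. Matching functions.** Fix Haar measures on $G(F_v)$ and $H(F_v)$. On the unit group of each étale $F_v$-algebra of degree $n$, fix a Haar measure that is invariant under automorphisms. At finite places it gives volume 1 to the maximal compact subgroup. Related elements thus have isomorphic centralizers $T_\gamma\simeq T_\delta$ with the same measure. For such elements put
$$O_\omega(f,\gamma)=|D_G(\gamma)|_v^{1/2}\int_{T_\gamma(F_v)\backslash G(F_v)}f(g^{-1}\gamma g)\,\omega_v(g)\,dg .$$
Define $O(\phi,\delta)$ on $H(F_v)$ in the same way, without the character.

We say that $f\in C_c^\infty(G(F_v))$ and $\phi\in C_c^\infty(H(F_v))$ *match* if, for every $G$-regular $\delta$,
$$O(\phi,\delta)=\begin{cases}\Delta_v(\delta,\gamma)\,O_\omega(f,\gamma)&\text{if $\delta$ is related to some $\gamma$,}\\ 0&\text{otherwise.}\end{cases}$$
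The right side does not depend on the choice of $\gamma$. If $f$ has regular semisimple support, it is a smooth compactly supported function on the $G$-regular classes. So such an $f$ matches some $\phi$ with $G$-regular support.

**2.3. Twisted characters.** Let $\pi_v$ be an irreducible unitary representation of $G(F_v)$ with $\omega_v\pi_v\simeq\pi_v$. An *$\omega$-operator* is an invertible operator $I$ such that $\pi_v(g)I=\omega_v(g)I\pi_v(g)$ for all $g$. It is unique up to a scalar.

The distribution $f\mapsto\mathrm{tr}(\pi_v(f)I)$ is non-zero and is supported on $\ker\omega_v$. Apply Harish-Chandra's regularity theorem to the eigenspaces of $I$, which are representations of this open subgroup of finite index. It shows that the distribution is a locally integrable function $\Theta^I_{\pi_v}$, smooth on the regular set.

Let $\tau_v$ be an irreducible unitary representation of $H(F_v)$, with character $\Theta_{\tau_v}$. Suppose that
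$$\mathrm{tr}(\pi_v(f)I)=\mathrm{tr}\,\tau_v(\phi)\tag{1}$$
for all matching pairs with regular and $G$-regular supports. By Weyl's integration formula, this is equivalent to
$$|D_G(\gamma)|_v^{1/2}\,\Theta_{\pi_v}^I(\gamma)=\sum_\delta\Delta_v(\delta,\gamma)\,|D_H(\delta)|_v^{1/2}\,\Theta_{\tau_v}(\delta)\tag{2}$$
for all regular semisimple $\gamma$. Here $\delta$ runs over the conjugacy classes of $H(F_v)$.

**2.4. Unramified places.** For almost all $v$ we may identify $A_v$ with $M_n(F_v)$, so that $E_v$ acts through an identification $\mathfrak o_v^n\simeq\mathfrak o_{E_v}^r$. We give volume 1 to $K_v=\mathrm{GL}_n(\mathfrak o_v)$ and to $\mathrm{GL}_r(\mathfrak o_{E_v})$.

Let $t=(t_u)_{u\mid v}$ be a Satake parameter of $H(F_v)$. Write $\mathrm{AI}_v(t)$ for the multiset of all $[E_u:F_v]$-th roots of all the members of the $t_u$. Define a homomorphism $b_v$ of spherical Hecke algebras by $\widehat{b_vh}(t)=\hat h(\mathrm{AI}_v(t))$. We use two standard facts.

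(a) For almost all $v$, every spherical function $h$ matches $b_vh$. This is Waldspurger's fundamental lemma [W]. For its formulation with $\Delta_v^*$, including the case where $E_v$ is not a field, see [HL] and [FL, §§3.2, 4.3].

(b) If $v$ splits completely in $E$, then $H(F_v)$ is a Levi subgroup of $G(F_v)$. Every $f$ matches its constant term $\phi$, and $\mathrm{tr}\,\tau_v(\phi)=\mathrm{tr}\,(\mathrm{Ind}\,\tau_v)(f)$. If $\phi(\delta)\ne0$, then $Q_\delta$ is the characteristic polynomial of an element of the support of $f$.

## 3. Discrete representations

**3.1. Classifications (reminders).** We use the following three theorems.

(a) [MW1] The discrete representations of $\mathrm{GL}_n$ occur with multiplicity one. They are the representations $u(\mu,k)$, where $k\mid n$ and $\mu$ is unitary cuspidal on $\mathrm{GL}_{n/k}$, and the pair $(\mu,k)$ is unique. At almost all $v$, the Satake parameter of $u(\mu,k)$ is the union of the $q_v^{-x}c_v(\mu)$ for $x=\frac{k-1}2,\frac{k-3}2,\dots,\frac{1-k}2$.

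(b) [B, BR] The discrete representations $\pi$ of $A^\times$ occur with multiplicity one. Each has the same components at almost all places as a unique $u(\mu,k)$, and this determines $\pi$. We write $\mathrm{JL}(\pi)=u(\mu,k)$.

(c) [AC, H] Let $\mu$ be unitary cuspidal on $\mathrm{GL}_a$, with $\omega\mu\simeq\mu$. Then the order $d$ of $\omega$ divides $a$. There is a unitary cuspidal $\mu_E$ on $\mathrm{GL}_{a/d}$ over $E$, with $d$ distinct Galois conjugates, such that $c_v(\mu)=\mathrm{AI}_v\,c_v(\mu_E)$ for almost all $v$.

Suppose that $\pi$ is discrete on $A^\times$ and $\omega\pi\simeq\pi$. By (a) and (b), $\omega\mu\simeq\mu$. We put
$$\tau=u(\mu_E,k).\tag{1}$$
Then $c_v(\pi)=\mathrm{AI}_v\,c_v(\tau)$ for almost all $v$. In particular, the central characters of $\pi$ and $\tau$ differ on $\mathbb A^\times$ by a character of order at most 2. Hence $\tau$ is trivial on $\mathfrak A_H=\mathfrak A_G=\mathbb R_{>0}$, and is a discrete representation of $H(\mathbb A)$.

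The *support* of $\pi$ is the multiset of the pairs $(\mu,x)$, with $x$ as in (a). The support of a representation parabolically induced from discrete representations is the union of the supports of the factors.

**3.2. A rigidity lemma.** Let $\Sigma$ be a finite multiset of pairs $(\mu,x)$, with $\mu$ unitary cuspidal and $x$ real. Write $c_v(\Sigma)$ for the union of the $q_v^{-x}c_v(\mu)$. The following lemma holds over any number field. It adapts [R, Proposition 2.1] to the presence of real exponents.

**Lemma 3.2.1.** *Let $\chi$ be a Hecke character of prime order $\ell>n^2+1$. Let $\Sigma$ and $\Sigma'$ be two such multisets, in which every $\mu$ has degree at most $n$. Suppose that $c_v(\Sigma)=c_v(\Sigma')$ for almost all $v$ with $\chi_v=1$. Then $\Sigma$ and $\Sigma'$ become equal when each $\mu$ is identified with its twists $\chi^i\mu$.*

*Proof.* Cancel the pairs which agree up to such a twist; this preserves the hypothesis. Suppose that some pairs remain, and choose one, $(\mu_0,x_0)$, with $x_0$ minimal. We may assume that it lies in $\Sigma$. For a large finite set $S$, put
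$$Z(s)=\prod_{i\bmod\ell}\ \frac{\prod_{(\mu,x)\in\Sigma}L^S(s+x-x_0,\check\mu_0\times\chi^i\mu)}{\prod_{(\mu,x)\in\Sigma'}L^S(s+x-x_0,\check\mu_0\times\chi^i\mu)} .$$
By [JS, Sh], none of these $L$-functions vanishes at $s=1$. One of them has a pole there exactly when $x=x_0$ and $\chi^i\mu\simeq\mu_0$. This happens in the numerator and not in the denominator, so $Z$ has a pole at $1$.

If $\chi_v=1$, the Euler factor of $Z$ at $v$ is $1$. Otherwise, it is a product of a bounded number of terms $(1-(yq_v^{-s})^\ell)^{\pm1}$, and $|y|\le q_v^{1-2/(n^2+1)}$ by [LRS]. Since $2\ell/(n^2+1)>1$, the Euler product converges absolutely on a half-plane containing $s=1$ in its interior. This is a contradiction. $\square$

## 4. Statement of the results

**4.1. Inner forms of $\mathrm{GL}_n$.** Let $G=A^\times$. On $L^2(X_G)$, let $I_\omega$ be the operator $\varphi\mapsto\omega\varphi$. By multiplicity one, it preserves the space of every $\omega$-stable discrete representation.

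**Theorem 4.1.1.** *Let $\pi$ be a discrete representation of $G(\mathbb A)$ with $\omega\pi\simeq\pi$, and let $\tau$ be as in 3.1 (1).*

*(i) The field $E$ embeds in $A$.*

*(ii) Fix an embedding. At every place $v$ there is a unique $\omega$-operator $I_v$ on $\pi_v$ satisfying 2.3 (2).*

*(iii) For almost all $v$, the operator $I_v$ fixes the spherical vector. On the space of $\pi$ we have $I_\omega=\bigotimes_vI_v$.*

**4.2. Parameters and packets.** A connected reductive group $G_0$ is *of inner type A* if the simply connected cover of its derived group has the form $\prod_i\mathrm{Res}_{F_i/F}\mathrm{SL}_1(A_i)$, with $A_i$ central simple over $F_i$. We first consider connected groups $G^\sharp$ such that
$$G_{\rm der}\subset G^\sharp\subset G=T\times\prod_i\mathrm{Res}_{F_i/F}A_i^\times,\tag{1}$$
where $T$ is any torus. The general case is reduced to this one in 4.4.

The discrete representations of $G$ are the products $\pi=\theta\otimes\bigotimes_i\pi_i$, and they have multiplicity one. Let $\Omega$ be the group of characters of $G(\mathbb A)$ that are trivial on $G(F)\mathfrak A_GG^\sharp(\mathbb A)$.

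**Definition 4.2.1.** A *discrete parameter* of $G^\sharp$ is an $\Omega$-orbit $\psi$ of discrete representations $\pi$ of $G(\mathbb A)$. Its group $\mathcal S_\psi$ is the stabilizer of $\pi$ in $\Omega$.

An element $\omega\in\mathcal S_\psi$ is trivial on $T(\mathbb A)$. On the other factors it is given by Hecke characters $\omega_i$ with $\omega_i\pi_i\simeq\pi_i$. These have bounded order and are unramified almost everywhere, outside a fixed finite set. So $\mathcal S_\psi$ is finite.

**Remark 4.2.2.** This is the usual substitute for parameters defined on the hypothetical Langlands group (cf. [LL, HS]). A parameter of $G^\sharp$ lifts to $G$. An element of its centralizer conjugates the lift into a twist of the lift by some $\omega\in\Omega$, and this identifies Arthur's group with our $\mathcal S_\psi$. Arthur's $\mathrm{SL}_2$ acts in the $i$-th factor by a multiple of one irreducible representation. So the element $s_\psi$ is central. Also, the adjoint representation of this $\mathrm{SL}_2$ has only odd-dimensional constituents, so $\varepsilon_\psi=1$.

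The subgroup $Z_G(F_v)G^\sharp(F_v)$ is normal, open and of finite index in $G(F_v)$. Therefore
$$\pi_v|_{G^\sharp(F_v)}=\bigoplus_{\rho_v\in\Pi_{\psi,v}}\rho_v\otimes W_{\rho_v},$$
where $\Pi_{\psi,v}$ is a finite set of irreducible unitary representations and the spaces $W_{\rho_v}$ are finite-dimensional.

For almost all $v$, the vectors of $\pi_v$ fixed by $K_v\cap G^\sharp(F_v)$ form a line. Indeed, a $K_v$-eigenvector among them makes a twist of $\pi_v$ spherical, and comparison of cuspidal supports shows that the twist is unramified. So $\Pi_{\psi,v}$ has a unique spherical member, of multiplicity one.

The *packet* $\Pi_\psi$ consists of the representations $\rho=\bigotimes_v\rho_v$ with $\rho_v\in\Pi_{\psi,v}$ for all $v$, and $\rho_v$ spherical for almost all $v$. We have
$$\pi|_{G^\sharp(\mathbb A)}=\widehat{\bigoplus}_{\rho\in\Pi_\psi}\rho\otimes W_\rho,\qquad W_\rho=\bigotimes_vW_{\rho_v}.\tag{2}$$

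**4.3. Endoscopic groups.** Let $\omega\in\mathcal S_\psi$. Theorem 4.1.1, applied to each pair $(\pi_i,\omega_i)$, provides
$$H=T\times\prod_i\mathrm{Res}_{E_i/F}\mathrm{GL}_{r_i},\qquad\tau=\theta\otimes\bigotimes_i\tau_i .$$
The maps $N_{E_i/F_i}\circ\det$ define a homomorphism $H\to G/G_{\rm der}$. Let $H^\sharp$ be the inverse image of $G^\sharp/G_{\rm der}$. This is the endoscopic group attached to $\omega$, with the $L$-embedding given by induction. The restriction of $\Theta_{\tau_v}$ to $H^\sharp(F_v)$ is the stable character attached to its parameter.

Let $\Delta_v$ be the product of the factors of 2.1 over all $i$ and all places of $F_i$ above $v$. It is taken to be zero unless the components in $T$ agree.

**Proposition 4.3.1.** *The restriction of $\Delta_v$ to $H^\sharp(F_v)\times G^\sharp(F_v)$ is a Langlands–Shelstad transfer factor, without the term $\Delta_{IV}$. The product $\prod_v\Delta_v$ is the canonical adelic transfer factor.*

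There are two usual sign conventions for these factors. They exchange $\omega$ and $\omega^{-1}$, which has no effect on the formula below.

**4.4. The multiplicity formula.**

**Theorem 4.4.1.** *Let $G^\sharp$ be as in 4.2 (1).*

*(i) Let $\psi$ be a discrete parameter and let $\omega\in\mathcal S_\psi$. At every place $v$ there are unique complex numbers $\langle\omega,\rho_v\rangle_v$ such that*
$$\sum_\delta\Delta_v(\delta,\gamma)\,|D_H(\delta)|_v^{1/2}\,\Theta_{\tau_v}(\delta)=|D_G(\gamma)|_v^{1/2}\sum_{\rho_v\in\Pi_{\psi,v}}\langle\omega,\rho_v\rangle_v\,\Theta_{\rho_v}(\gamma)$$
*for all strongly regular $\gamma\in G^\sharp(F_v)$. Here $\delta$ runs over the stable conjugacy classes of $H^\sharp(F_v)$.*

*(ii) For $\rho\in\Pi_\psi$, almost all factors of $\langle\omega,\rho\rangle=\prod_v\langle\omega,\rho_v\rangle_v$ equal $1$. The product is independent of all auxiliary choices. As a function of $\omega$, it is the character of a representation of $\mathcal S_\psi$ on $W_\rho$.*

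*(iii) We have*
$$L^2_{\rm disc}(X_{G^\sharp})\simeq\widehat{\bigoplus}_\psi\ \widehat{\bigoplus}_{\rho\in\Pi_\psi}m_\psi(\rho)\,\rho,\qquad m_\psi(\rho)=\frac1{|\mathcal S_\psi|}\sum_{\omega\in\mathcal S_\psi}\langle\omega,\rho\rangle .$$

Now let $G_0$ be any group of inner type A. Let $G^\sharp$ be the fibre product of $G_0$ and $\prod_i\mathrm{Res}_{F_i/F}A_i^\times$ over their common adjoint group. This is a $z$-extension of $G_0$, with kernel $Z_1=\prod_i\mathrm{Res}_{F_i/F}\mathbb G_m$. It satisfies 4.2 (1) with $T=G^\sharp/G^\sharp_{\rm der}$.

Endoscopy for $G_0$ is defined through such an extension [LS, §4.4]. The discrete parameters of $G_0$ are those of $G^\sharp$ whose central character is trivial on $Z_1(\mathbb A)$. By Hilbert's Theorem 90, $L^2(X_{G_0})$ is the space of $Z_1(\mathbb A)$-invariants in $L^2(X_{G^\sharp})$. Taking invariants in (iii) gives the following.

**Corollary 4.4.2.** *Arthur's multiplicity formula, in the form of Theorem 4.4.1, holds for every connected reductive group of inner type A over a number field.*

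## 5. Comparison of the trace formulas

In this section and the next, $G=A^\times$, and $\pi,\omega,\tau$ are as in Theorem 4.1.1. Statements involving functions on $H$ assume that an embedding $E\subset A$ is given. The others do not.

**5.1. The auxiliary character and the test functions.** Let $S$ be a finite set of places containing the archimedean ones, such that the ring of $S$-integers is principal. We require that, for $v\notin S$, all the data are unramified and $c_v(\pi)=\mathrm{AI}_v\,c_v(\tau)$. When an embedding is given, we also require 2.4 (a) outside $S$. Any larger set has the same properties.

Choose a prime $\ell>n^2+1$, and let $U_S$ be the group of $S$-units. Choose a place $w\notin S$, prime to $\ell$, which splits completely in $E(\zeta_\ell,U_S^{1/\ell})$. The residue field at $w$ has a multiplicative character $\chi_0$ of order $\ell$, and $\chi_0$ is trivial on $U_S$.

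Put $J_S=\prod_{v\in S}F_v^\times\times\prod_{v\notin S}\mathfrak o_v^\times$. Then $\mathbb A^\times=F^\times J_S$ and $F^\times\cap J_S=U_S$. So the character $x\mapsto\chi_0(x_w)$ of $J_S$ extends to a Hecke character $\chi$ of order $\ell$. It is trivial at the places of $S$ and ramified only at $w$. Put
$$V=\{v\notin S:\chi_v=1\},\qquad\chi_E=\chi\circ N_{E/F}.$$

Choose $a\in\mathfrak o_w^\times$ with $\chi_w(a)\neq1$, and put
$$t=\mathrm{diag}(a,\dots,a,a^{1-n})\in\mathrm{GL}_n(\mathfrak o_w).$$
Let $\mathcal I\subset K_w$ be the subgroup of matrices with upper triangular unipotent reduction. We use the following matching functions $f=\bigotimes f_v$ and $\phi=\bigotimes\phi_v$.

- For $v\in S$, the function $f_v$ has regular semisimple support, and $\phi_v$ is a matching function as in 2.2.
- At $w$, the function $f_w$ is the characteristic function of $t\mathcal I$, and $\phi_w$ is its constant term.
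- For $v\in V$, the function $f_v=h_v$ is spherical and $\phi_v=b_vh_v$. Almost all $h_v$ are the unit element.
- At the remaining places, both functions are the unit element.

Write $h=\bigotimes_{v\in V}h_v$, and let $f_0,\phi_0$ be the functions obtained when $h$ is the unit element. Since $\det t=1$, we have
$$\chi f_0=f_0,\qquad\chi_E\phi_0=\phi_0.\tag{1}$$

**Lemma 5.1.1.** *We have $\mathrm{tr}\,\pi_w(f_w)=\mathrm{tr}\,\tau_w(\phi_w)>0$.*

*Proof.* The representation $\mathrm{Ind}\,\tau_w$ is irreducible [Be] and spherical. It has the same Satake parameter as $\pi_w$, so it is isomorphic to $\pi_w$. The equality now follows from 2.4 (b).

The representation $\pi_w$ is a subquotient of an unramified principal series. By the Bruhat decomposition, $t$ acts trivially on the $\mathcal I$-fixed vectors of that series. Hence $\mathrm{tr}\,\pi_w(f_w)=\mathrm{vol}(\mathcal I)\dim\pi_w^{\mathcal I}>0$. $\square$

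**5.2. The geometric sides.**

**Lemma 5.2.1.** *Let $Q\in F[X]$ be monic of degree $n$. Suppose that $Q$ is integral with unit constant term at every $v\notin S\cup V$, and that it is congruent at $w$ to the characteristic polynomial of $t$. Then $Q$ is irreducible.*

*Proof.* Let $Q_1$ be a monic factor of degree $j$, with $0<j<n$, and put $c=(-1)^jQ_1(0)\in F^\times$.

For $v\in S\cup V$ we have $\chi_v(c)=1$, because $\chi_v$ is trivial. For the other places $v\neq w$ we have $\chi_v(c)=1$, because $c$ is a unit and $\chi_v$ is unramified. The product formula gives $\chi_w(c)=1$.

On the other hand, $c$ is congruent at $w$ to a product of $j$ eigenvalues of $t$. Such a product is $a^j$ or $a^{j-n}$. Since $\ell>n$, neither lies in the kernel of $\chi_w$. $\square$

Let $J^G(f,\omega)$ be the distribution in the non-invariant trace formula for $(G,\omega)$ [LW]. Let $J^H(\phi)$ be the corresponding untwisted distribution for $H$. Both are formed from the integrals $f^1,\phi^1$ of the test functions over $\mathfrak A_G=\mathfrak A_H$, for the same Haar measure.

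**Proposition 5.2.2.** *If $E$ does not embed in $A$, then $J^G(f,\omega)=0$. If it does, then $J^H(\phi)=d\,J^G(f,\omega)$.*

*Proof.* Let $P=MN$ be a parabolic subgroup of $G$, and suppose that
$$f^1(x^{-1}\gamma ux)\neq0,\qquad\gamma\in M(F),\quad u\in N(\mathbb A),\quad x\in G(\mathbb A).$$
The elements $\gamma u$ and $\gamma$ have the same reduced characteristic polynomial. By Lemma 5.2.1 it is irreducible. Thus $P=G$ and $\gamma$ is regular elliptic.

All the parabolic correction terms in Arthur's truncated kernel therefore vanish. We obtain the finite sum
$$J^G(f,\omega)=\sum_{\gamma}\Big(\int_{X_{T_\gamma}}\omega(y)\,dy\Big)\int_{T_\gamma(\mathbb A)\backslash G(\mathbb A)}f^1(x^{-1}\gamma x)\,\omega(x)\,dx$$
over regular elliptic conjugacy classes. A term is understood to be zero when its first factor is zero. By class field theory, that factor is $\mathrm{vol}(X_{T_\gamma})$ if $E$ embeds in the field $F[\gamma]$, and is zero otherwise. This proves the first assertion.

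By 2.4 (b), Lemma 5.2.1 also applies to the polynomials $Q_\delta$ occurring for $\phi$. So $J^H(\phi)$ is the analogous sum over the classes $\delta\in H(F)$ for which $Q_\delta$ is irreducible.

Suppose that such a $\delta$ contributes. By the definition of matching, the field $F[X]/(Q_\delta)$ embeds locally in $A$ at every place. By the Albert–Brauer–Hasse–Noether theorem it embeds in $A$. Hence $\delta$ is related to a unique conjugacy class $\gamma\in G(F)$.

Conversely, if $E$ embeds in $F[\gamma]$, it does so in exactly $d$ ways. These give the $d$ distinct classes $\delta$ related to $\gamma$. For each of them the two tori have the same volume. The two adelic orbital integrals are equal, by matching, 2.1 (1), the invariance of $\Delta_v$ under positive scalars, and the product formula for the discriminants. $\square$

**5.3. The spectral sides.** For $v\in V$, let $Y_v$ be the compact space of multisets of $n$ complex numbers which have absolute values in $[q_v^{-n/2},q_v^{n/2}]$ and are stable under $z\mapsto\bar z^{-1}$. It contains the Satake parameters of the unitary spherical representations of $G(F_v)$, and the images under $\mathrm{AI}_v$ of those of $H(F_v)$.

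Put $Y=\prod_{v\in V}Y_v$. The Satake transforms $\hat h$ span an algebra of functions on $Y$ which separates points and is stable under complex conjugation. By the Stone–Weierstrass theorem,

$(1)$ *a finite complex measure on $Y$ is determined by the integrals of the $\hat h$.*

A unitary representation $\pi'$ of $G(\mathbb A)$, induced from an irreducible representation and spherical at $V$, defines a point $c_V(\pi')\in Y$. For $H$ we use the same notation, after applying the maps $\mathrm{AI}_v$.

**Lemma 5.3.1.** *Fix $f_0$. There is a finite complex measure $m_G$ on $Y$ such that $J^G(f,\omega)=\int\hat h\,dm_G$ for all $h$. Suppose that $c\in Y$ does not come from a representation induced from a discrete representation of a proper Levi subgroup. Then*
$$m_G(\{c\})=\sum_{\pi'}\mathrm{tr}(\pi'(f_0)I_\omega),$$
*where $\pi'$ runs over the $\omega$-stable discrete representations with $c_V(\pi')=c$. The same statements hold for $J^H(\phi)$, with a measure $m_H$ and without $I_\omega$.*

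*Proof.* Arthur's spectral expansion, in the twisted form of [LW, §14.3], writes $J^G(f,\omega)$ as a finite linear combination of terms
$$\int_{i(\mathfrak a_L^G)^*}\mathrm{tr}\big(\mathcal M_L(P,\lambda)\,\rho_P(\lambda,f)\,U\big)\,d\lambda .\tag{2}$$
Here $M\subset L$ are Levi subgroups and $P$ is a parabolic subgroup with Levi factor $M$. The representation $\rho_P(\lambda)$ is induced from $L^2_{\rm disc}(X_M)$ twisted by $\lambda$, and $\mathcal M_L(P,\lambda)$ is Arthur's weight operator. The operator $U$ is unitary: it is an intertwining operator composed with multiplication by $\omega$.

For $M=L=G$, the term is the trace of $f$ composed with $I_\omega$ on $L^2_{\rm disc}(X_G)$, and its coefficient is $1$. In all cases, the trace norm of $\mathcal T(\lambda)=\mathcal M_L(P,\lambda)\rho_P(\lambda,f_0)$ is integrable in $\lambda$ [FLM, Theorem 3].

For a discrete representation $\pi_M$ of $M$, let $p_{\pi_M}$ be the projection onto the corresponding summand of $\rho_P(\lambda)$. The integrand in (2) is
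$$\sum_{\pi_M}\hat h\big(c_V(\mathrm{Ind}\,\pi_{M,\lambda})\big)\,\mathrm{tr}\big(\mathcal T(\lambda)\,p_{\pi_M}U\big),$$
where only the $\pi_M$ that are spherical at $V$ occur. Moreover,
$$\sum_{\pi_M}\big|\mathrm{tr}(\mathcal T(\lambda)p_{\pi_M}U)\big|\le\|\mathcal T(\lambda)\|_1 .$$
So (2) is the integral of $\hat h$ against a finite measure.

Suppose that $L\neq G$. The map $\lambda\mapsto c_V(\mathrm{Ind}\,\pi_{M,\lambda})$ has countable fibres, as one sees already at a single place of $V$. These fibres have Lebesgue measure zero, so the measure has no atoms.

If $L=G$, the measure is carried by the countable set of points $c_V(\mathrm{Ind}\,\pi_M)$. Only $M=G$ can then contribute at $c$. The proof for $H$ is the same. $\square$

## 6. On the operator $I_\omega$

**6.1. The masses at $c_V(\pi)$.** Put $c=c_V(\pi)$, and recall that $\mathrm{JL}(\pi)=u(\mu,k)$.

**Lemma 6.1.1.** *We have $m_G(\{c\})=\ell\,\mathrm{tr}(\pi(f_0)I_\omega)$.*

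*Proof.* Let $\pi'$ be induced from discrete representations whose transfers are $u(\mu_j,k_j)$, and suppose that $c_V(\pi')=c$. By Lemma 3.2.1, the supports of $\pi$ and $\pi'$ agree up to twists by powers of $\chi$.

Consider a block with $k_j$ maximal. Comparing the largest exponents gives $k_j=k$ and $\mu_j\simeq\chi^i\mu$ for some $i$. This block already has degree $n$, so it is the only one. By 3.1 (b), $\pi'=\chi^i\pi$.

Conversely, all the $\chi^i\pi$ are $\omega$-stable and give the point $c$. They are distinct for $i$ modulo $\ell$, because their central characters are. Multiplication by $\chi$ commutes with $I_\omega$. So, by 5.1 (1), each of them contributes $\mathrm{tr}(\pi(f_0)I_\omega)$ in Lemma 5.3.1. $\square$

**Lemma 6.1.2.** *We have $m_H(\{c\})=d\ell\,\mathrm{tr}\,\tau(\phi_0)$.*

*Proof.* Let $\tau'$ be induced from discrete representations of a Levi subgroup of $H$, and suppose that $c_V(\tau')=c$. Let $u$ be a place of $E$ above $v\in V$. Raising the Satake eigenvalues to the power $[E_u:F_v]$ gives
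$$\bigcup_{j\bmod d}c_u(\tau'^{\,\sigma^j})=\bigcup_{j\bmod d}c_u(\tau^{\sigma^j}).$$
Since $\ell\nmid d$, the character $\chi_E$ has order $\ell$. For the same reason, these $u$ are, up to a finite set, exactly the places where $\chi_E$ is trivial.

Apply Lemma 3.2.1 over $E$ to the unions of the supports of the Galois conjugates. Comparing the largest exponents shows that $\tau'$ has a block $u(\chi_E^i\mu_E^{\sigma^j},k)$. This block has degree $r$. Hence $\tau'=\chi_E^i\tau^{\sigma^j}$, and $\tau'$ is discrete.

All these representations give the point $c$, and there are $d\ell$ of them. Indeed, applying $\mathrm{AI}_v$ at almost all places recovers $\chi^i\pi$, and hence $i$. Then 3.1 (c) determines $j$.

By 5.1 (1), the twist by $\chi_E^i$ does not change the trace of $\phi_0$. By 2.1 (2), the orbital integrals of $\phi_v$ satisfy $O(\phi_v,\sigma\delta)=\epsilon_vO(\phi_v,\delta)$. Since $\prod_v\epsilon_v=1$, Weyl's integration formula gives $\mathrm{tr}\,\tau^{\sigma^j}(\phi_0)=\mathrm{tr}\,\tau(\phi_0)$. We conclude by Lemma 5.3.1. $\square$

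**6.2. Proof of Theorem 4.1.1.** By Schur's lemma, we can write $I_\omega=\bigotimes_vI'_v$ on the space of $\pi$. Here each $I'_v$ is an $\omega$-operator, and it fixes the spherical vector for $v\notin S$. Since $\omega_w=1$, the operator $I'_w$ is the identity. Thus
$$\mathrm{tr}(\pi(f_0)I_\omega)=\mathrm{tr}\,\pi_w(f_w)\prod_{v\in S}\mathrm{tr}(\pi_v(f_v)I'_v).$$
By 2.3 and Lemma 5.1.1, this is non-zero for suitable functions $f_v$ with regular support.

If $E$ did not embed in $A$, Proposition 5.2.2 and 5.3 (1) would give $m_G=0$. This contradicts Lemma 6.1.1, and proves (i).

Fix an embedding. The same two statements now give $m_H=d\,m_G$. Take the masses at $c$, and cancel the factor at $w$ by Lemma 5.1.1. We obtain
$$\prod_{v\in S}\mathrm{tr}(\pi_v(f_v)I'_v)=\prod_{v\in S}\mathrm{tr}\,\tau_v(\phi_v)\tag{1}$$
for all matching pairs with regular supports.

The left side is not identically zero. Varying one pair at a time, we find constants $z_v\ne0$ such that
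$$\mathrm{tr}(\pi_v(f_v)I'_v)=z_v\,\mathrm{tr}\,\tau_v(\phi_v),\qquad\prod_{v\in S}z_v=1.$$
Put $I_v=z_v^{-1}I'_v$ for $v\in S$, and $I_v=I'_v$ for $v\notin S$. Then $\bigotimes_vI_v=I_\omega$, and 2.3 (1) holds at every $v\in S$.

Finally, let $v\notin S$. The identity (1) does not involve $w$ or $\chi$, and it also holds with $S\cup\{v\}$ in place of $S$. Comparing the two identities gives 2.3 (1) at $v$. Uniqueness follows from Schur's lemma and the non-vanishing of the twisted character. This proves (ii) and (iii). $\square$

## 7. Proof of the results of 4.3 and 4.4

We return to the notation of 4.2.

**7.1. Restriction of the discrete spectrum.** Let $D^\sharp$ be the torus $G/G^\sharp$. The map $G(\mathbb A)\to D^\sharp(\mathbb A)$ is open, and it sends $\mathfrak A_G$ onto $\mathfrak A_{D^\sharp}$. It follows that
$$C=G(\mathbb A)/G(F)\mathfrak A_GG^\sharp(\mathbb A)$$
is a locally compact abelian group. It is compact because $X_G$ has finite volume, and its dual is $\Omega$. The image of $Z_G(\mathbb A)K$ in $C$ is open for every compact open subgroup $K$ of the finite adelic points of $G$.

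We have $G(F)\mathfrak A_G\cap G^\sharp(\mathbb A)=G^\sharp(F)\mathfrak A_{G^\sharp}$. Hence $X_{G^\sharp}$ embeds in $X_G$, and its translates are the fibres of $X_G\to C$. Normalize the measures so that $\mathrm{vol}(C)=1$ and
$$\int_{X_G}\varphi=\int_C\int_{X_{G^\sharp}}\varphi(yg)\,dy\,dg .$$

The next lemma extends to the discrete spectrum the description of restricted cusp forms in [LL, HS].

**Lemma 7.1.1.** *Choose one representative $\pi$ in each orbit $\psi$. Restriction of functions induces an isomorphism of $G^\sharp(\mathbb A)$-representations*
$$\widehat{\bigoplus}_\psi\ \pi^{\mathcal S_\psi}\simeq L^2_{\rm disc}(X_{G^\sharp}),$$
*where $\mathcal S_\psi$ acts on $\pi$ by the operators $I_\omega$.*

*Proof.* Let $\varphi\in\pi$ and $\varphi'\in\pi'$ be smooth vectors in two of the representatives. For $g\in C$, put
$$k(g)=\int_{X_{G^\sharp}}\varphi(yg)\,\overline{\varphi'(yg)}\,dy .$$
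When $\varphi=\varphi'$, this function is integrable and invariant under an open subgroup of $C$, so it is finite everywhere. In general it transforms by a character under an open subgroup. It is therefore a finite linear combination of characters of $C$, and
$$k(1)=\sum_{\omega\in\Omega}\langle\omega\varphi,\varphi'\rangle_{L^2(X_G)} .$$
This sum vanishes if $\pi\neq\pi'$. If $\pi=\pi'$ and $\varphi$ is $\mathcal S_\psi$-invariant, it equals $|\mathcal S_\psi|\langle\varphi,\varphi'\rangle$.

Thus restriction, rescaled on each summand, embeds $\widehat\bigoplus\pi^{\mathcal S_\psi}$ isometrically in $L^2(X_{G^\sharp})$. By 4.2 (2), the image lies in the discrete spectrum. Since $\varphi$ and $\omega\varphi$ have the same restriction for $\omega\in\Omega$, the image contains the restriction of every smooth vector of every discrete representation of $G$.

Suppose that the image is a proper subspace. Its orthogonal complement in the discrete spectrum then contains a non-zero square-integrable automorphic form $\varphi$. We extend $\varphi$ to $X_G$.

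Choose a subspace $\mathfrak b$ of the archimedean Lie algebra of $Z_G$ which maps isomorphically onto the archimedean Lie algebra of $D^\sharp$ modulo $\mathrm{Lie}\,\mathfrak A_{D^\sharp}$. Choose a small ball $\mathcal B\subset\mathfrak b$, and a small compact open subgroup $K$ such that $K\cap G^\sharp(\mathbb A)$ fixes $\varphi$. Since $D^\sharp(F)$ is discrete in $D^\sharp(\mathbb A)/\mathfrak A_{D^\sharp}$, the map $(b,\kappa)\mapsto\exp(b)\kappa$ identifies $\mathcal B\times K/(K\cap G^\sharp(\mathbb A))$ with an open subset of $C$.

Take $\beta\in C_c^\infty(\mathcal B)$ with $\beta(0)=1$. Define
$$\Phi(y\exp(b)\kappa)=\beta(b)\varphi(y)\qquad(y\in X_{G^\sharp},\ b\in\mathcal B,\ \kappa\in K),$$
and put $\Phi=0$ elsewhere. This function is smooth, square-integrable and $K$-invariant. At the archimedean places it is finite under a maximal compact subgroup of $G_{\rm der}$, and under the centre of the enveloping algebra of $G_{\rm der}$.

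Let $\Phi_\xi$ be its Fourier component for a character $\xi$ of the compact group $X_{Z_G}$. Then $\Phi_\xi$ satisfies the same finiteness conditions for $G$ itself. So it is a square-integrable automorphic form, and hence a finite sum of smooth vectors in discrete representations [BJ]. Its restriction is therefore orthogonal to $\varphi$.

Consequently all Fourier coefficients of the continuous function
$$z\longmapsto\int_{X_{G^\sharp}}\Phi(yz)\,\overline{\varphi(y)}\,dy$$
on $X_{Z_G}$ vanish. But its value at $1$ is $\|\varphi\|^2\neq0$. This is a contradiction. $\square$

**7.2. Proof of Theorem 4.4.1.** Let $\omega\in\mathcal S_\psi$. Applying Theorem 4.1.1 to each factor of $G$ gives operators $I_v$ on $\pi_v$ which satisfy 2.3 (2), and such that $\bigotimes_vI_v=I_\omega$.

Each $I_v$ commutes with $Z_G(F_v)G^\sharp(F_v)$, so it acts on the spaces $W_{\rho_v}$. Computing the twisted character on this open subgroup gives
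$$\Theta_{\pi_v}^{I_v}(\gamma)=\sum_{\rho_v\in\Pi_{\psi,v}}\mathrm{tr}(I_v\mid W_{\rho_v})\,\Theta_{\rho_v}(\gamma),\qquad\gamma\in G^\sharp(F_v).$$
Every $\delta$ related to such a $\gamma$ lies in $H^\sharp(F_v)$, and its $H(F_v)$-conjugacy class is its stable class in $H^\sharp(F_v)$. So (i) holds with
$$\langle\omega,\rho_v\rangle_v=\mathrm{tr}(I_v\mid W_{\rho_v}).$$
Uniqueness follows from the linear independence of characters.

By Theorem 4.1.1 (iii), almost all of these numbers equal $1$, and
$$\langle\omega,\rho\rangle=\mathrm{tr}(I_\omega\mid W_\rho).$$
The right side involves no auxiliary choice. It is also unchanged when $\pi$ is twisted by an element of $\Omega$. Since $\omega\mapsto I_\omega$ is a homomorphism, this proves (ii).

Finally, the multiplicity of $\rho$ in $\pi^{\mathcal S_\psi}$ is $\dim W_\rho^{\mathcal S_\psi}$, which equals $m_\psi(\rho)$. Lemma 7.1.1 gives (iii). $\square$

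**7.3. Proof of Proposition 4.3.1.** Suppose first that all the algebras are split. Up to a constant, $\Delta_v^*$ is the Kottwitz–Shelstad factor for $(\mathrm{GL}_n,\omega)$ [HI, Remark 1.1]. The case where $E_v$ is not a field reduces to that of a field by descent to a Levi subgroup (cf. [FL, §3.2]). For quasi-split groups with the same derived group, the twisted factor for $(G,\omega)$ restricts to the Langlands–Shelstad factor for $G^\sharp$ [X, §3]. This proves the local assertion in the split case.

In general, only the relative term $\Delta_{III_1}$ of [LS, §3.4] involves the inner twist. We give the computation for one algebra $A$; it is multiplicative in the factors.

Within a stable class, the Langlands–Shelstad factor varies by a character of the first cohomology of the centralizer. This character does not depend on the inner form, and by the split case it is the one given by $\omega_v$. So it suffices to consider pairs $(\delta_j,\gamma_j)$, for $j=1,2$, with $\gamma_j\in B_v^\times$ having characteristic polynomial $P_{\delta_j}$ over $E_v$. We must show that $\Delta_{III_1}=1$ on these pairs.

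Choose the inner twist $\Psi$ so that it carries $E\subset A$ to the standard copy of $E$ in $M_n(F)$. Its cocycle then lifts to a cochain $u$ with values in $H\cap\mathrm{SL}_n$. Choose $g_j\in H_{\rm der}(\overline F_v)$ conjugating $\Psi(\gamma_j)$ to $\delta_j$. Put
$$v_j(s)=g_j\,u(s)\,s(g_j)^{-1}\in T_j,\qquad s\in\mathrm{Gal}(\overline F_v/F_v),$$
where $T_j$ is the centralizer of $\delta_j$ in $\mathrm{SL}_n$.

By definition, $\Delta_{III_1}$ pairs the cocycle $(v_1^{-1},v_2)$ in the torus
$$U=(T_1\times T_2)/\{(z^{-1},z):z\in Z_{\mathrm{SL}_n}\}$$
with the endoscopic element in $\widehat U$. Let $E^1$ be the norm-one torus of $E/F$, and consider the homomorphism
$$U\longrightarrow E^1,\qquad(t_1,t_2)\longmapsto{\det}_E(t_1t_2).$$
The endoscopic element is the image under the dual homomorphism of the class of $(1,\zeta_d,\dots,\zeta_d^{d-1})$. This class is Galois-invariant in $\widehat{E^1}=(\mathbb C^\times)^d/\mathbb C^\times$. But $\det_Ev_1=\det_Eu=\det_Ev_2$, so the cocycle has trivial image in $E^1$. Hence $\Delta_{III_1}=1$.

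It follows that $\prod_v\Delta_v$ is proportional to the canonical adelic factor. Both equal $1$ on related rational pairs, by 2.1 (1) and [LS, §6.4]. Such pairs exist: take regular elements of reduced norm one over $F_i$ in maximal subfields of the algebras $B_i$. So the two factors are equal. $\square$
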